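# Constrained clustering in the plane: A polynomial-time approximation scheme for balanced and capacitated $k$-means

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of dividing $n$ points in the plane into $k$ clusters of equal size with the smallest possible moment of inertia. We show that a $(1+\varepsilon)$-approximation can be computed deterministically in polynomial time, with $k$ part of the input. The same holds under a common capacity, and under common lower and upper size bounds of bounded ratio. No constraint is violated. The best previous scheme for capacitated $k$-means takes quasi-polynomial time. In electoral district design, the result yields population-balanced power diagrams whose moment of inertia is arbitrarily close to the global optimum.

## 1 Introduction

**Constrained Clustering.** Let $X$ be a multiset of $n$ points in $\mathbb Q^2$, and let $k\le n$ and $0\le\kappa^-\le\kappa^+\le n$ be integers with $k\kappa^-\le n\le k\kappa^+$. A *clustering* is a partition of $X$ into clusters $C_i$, together with a *site* $s_i\in\mathbb R^2$ for each cluster. It is *feasible* if there are $k$ clusters and $\kappa^-\le|C_i|\le\kappa^+$ for all $i$. Its *cost* is
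$$\sum_i\sum_{x\in C_i}|x-s_i|^2 .$$
The best sites are the centroids, and the cost is then the *moment of inertia*. Let $\mathrm{OPT}$ be the least cost of a feasible clustering. The case $\kappa^-=\kappa^+$ is *balanced $k$-means*, and the case $\kappa^-=0$ is *uniform capacitated $k$-means*.

**Theorem 1.** *Let $\varepsilon\in(0,1)$ and $\beta\ge1$. If $\kappa^-=0$ or $\kappa^+\le\beta\kappa^-$, a feasible clustering of cost at most $(1+\varepsilon)\mathrm{OPT}$ can be computed deterministically in time $n^{\mathrm{poly}(\beta/\varepsilon)}$ times a polynomial in the input length.*

**Electoral District Design.** The moment of inertia is a standard measure of the compactness of districts [13, 17]. Brieden, Gritzmann and Klemm [4] show that, once the sites are given, one linear program provides an optimal balanced clustering and a corresponding diagram. The remaining difficulty is the choice of sites. They use approximate norm maximization in dimension $2k$, following [3], and note that this becomes an obstacle for large $k$. Balanced variants of Lloyd's method [2, 9] give only local optima. Theorem 1 solves the site selection problem to any fixed accuracy.

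**Earlier Approximation Results.** Without size constraints, planar $k$-means has a polynomial-time approximation scheme [8, 12]. With capacities there are schemes whose running time is exponential in $k$ [10].

The closest earlier work is by Cohen-Addad [7]. For uniform capacities and a given set of candidate sites, that paper gives a polynomial-time scheme for planar $k$-median, where distances are not squared. For $k$-means it states a quasi-polynomial scheme. Recently, Cheng, Mo and Ding [5] obtained a ratio arbitrarily close to $5-4\varepsilon$ for low-dimensional Euclidean $k$-means in polynomial time, using $(1+\varepsilon)k$ clusters. We know of no published polynomial-time algorithm for planar $k$-means that has even a constant ratio and respects both $k$ and the sizes.

**Constrained Clustering via Planar Flows.** With squared distances, the cheapest way to correct an imbalance is often to pass it along a row of nearby clusters. The relevant geometry is therefore that of a weighted planar graph, which can be very different from the Euclidean one.

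We first show that points may be allowed to stop on the way to their sites, for a fee, at almost no loss. This turns the problem into a flow problem on a planar graph with nonconvex costs at the vertices. We then decompose this graph so that the flow across each cut is described well enough by $O(\log n)$ bits *in total*. A dynamic program combines the local solutions.

Le [19] recently embedded planar graphs into graphs of logarithmic treewidth. Our decomposition shares two ideas with that work: a local radius defined by the weight of balls, and a minimax argument that removes the dependence on the weights. Logarithmic treewidth does not directly suffice here, since storing an approximate flow value at each of $\log n$ portals takes superpolynomial time. We need separators along which the resolution changes gradually.

**Organization of the Paper.** Section 2 reduces Theorem 1 to an improvement step. Section 3 treats clusterings with intermediate stops. Sections 4 and 5 contain the decomposition and the dynamic program, and do not refer to clustering. Section 6 completes the proof, and Section 7 returns to district design.

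## 2 Definitions and Methodology

We write $\kappa=\kappa^+$ and denote closed discs by $B(z,r)$. Constants in $O(\cdot)$ are absolute, and those in $O_\varepsilon(\cdot)$ are polynomial in $\beta/\varepsilon$. We may assume that $\varepsilon$ is a small rational number, and it suffices to reach the ratio $1+O(\varepsilon)$.

### 2.1 Normalization

The case $\mathrm{OPT}=0$ is easy. The possible numbers of clusters at each location form an interval, and one checks whether these numbers can add up to $k$.

Otherwise, guess the largest $\ell_\infty$-diameter $D$ of a cluster in an optimal solution, among $O(n^2)$ possibilities. Then $D^2/2\le\mathrm{OPT}\le2nD^2$. In each coordinate, shorten to $4nD$ every longer gap between consecutive values. A cluster that spans a shortened gap costs at least $8n^2D^2$, so near-optimal clusterings are unaffected.

Now scale so that $D=4n/\varepsilon$ and round the points to $\mathbb Z^2$. This changes the square root of every cost by at most $\sqrt n\le\varepsilon\sqrt{\mathrm{OPT}}$. We may thus assume that
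$$X\subset\mathbb Z^2\cap[0,N_0]^2,\qquad \mathrm{OPT}\ge n,$$
where $N_0=O(n^3/\varepsilon)$ is a power of two.

Let $m$ be an integer equal to a sufficiently large constant times $\lceil\beta/\varepsilon^2\rceil$, and put $M=m^3$. There are polynomially many possible centroids. If $k<M$, we try all $k$-tuples of them and solve a minimum-cost flow problem for each. So assume $k\ge M$.

### 2.2 Reference Clusterings

A *reference* is a feasible clustering with sites in $\mathbb Z^2\cap[0,N_0]^2$.

**Proposition 2.** *Given a reference of cost $\Phi_0$, a feasible clustering of cost at most $\mathrm{OPT}+O(\varepsilon)(\mathrm{OPT}+\Phi_0)$ can be computed in time $n^{O_\varepsilon(1)}$.*

*Proof of Theorem 1.* Every reference has $\Phi_0\le2N_0^2\,\mathrm{OPT}$. Applying Proposition 2 and rounding the resulting centroids gives a reference of cost at most $3\,\mathrm{OPT}+\Phi_0/2$. After $O(\log N_0)$ rounds we have $\Phi_0\le7\,\mathrm{OPT}$. One more application finishes the proof. ∎

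From now on, fix a reference, and let $c(x)$ be the reference site of $x$. Define
$$\rho(z)=\max\{1,\ \text{distance from $z$ to the $M$-th nearest reference site}\},$$
counting sites with multiplicity. The function $\rho$ is 1-Lipschitz.

## 3 Routed Clusterings

A *routed clustering* is a feasible clustering in which each point $x$ has a *route* $(z_0,\dots,z_t)$, $t\ge1$, ending at its site $z_t$. The points $z_1,\dots,z_{t-1}$ are *relays*. The route costs
$$M|x-z_0|^2+\sum_{i=1}^t|z_i-z_{i-1}|^2+M\sum_{i=1}^{t-1}\rho(z_i)^2 . \tag{1}$$
The cost of a routed clustering is the sum of its route costs.

Relays can make a single route much cheaper. We will show that they hardly lower the optimum. The proof opens some extra sites, and the following lemma closes them again. A statement with a similar purpose is central to [7], and transport forests are also used to close sites in [5].

**Lemma 3.** *Let two clusterings with clusters of size at most $\kappa$ have $k_1,k_2$ sites and costs $F_1,F_2$. For every integer $p\ge1$, one can compute in polynomial time such a clustering with at most $k_1+p-(k_1-k_2-p)/(p+1)$ sites and cost at most $F_1+12(F_1+F_2)/p$.*

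*Proof.* Call the sites $s_i$ and $s'_j$, and let $n_{ij}$ be the number of points common to their clusters. Then $\sum n_{ij}|s_i-s'_j|^2\le2(F_1+F_2)$. Replace $(n_{ij})$ by an optimal vertex of the transportation problem with the same marginals. It is integral, and its support is a forest.

Distribute the points of $s_i$ over the edges $ij$ accordingly. Give $s_i$ the weight equal to the cost of sending its points to the corresponding $s'_j$, and give each $s'_j$ weight zero. The total weight $W$ is at most $6(F_1+F_2)$.

Delete at most $p$ vertices so that every remaining tree has weight at most $W/p$. Pack these trees into $p+1$ possibly empty groups of weight at most $2W/p$. In some group, the sites $s_i$ outnumber the sites $s'_j$ by at least $(k_1-k_2-p)/(p+1)$. Close the $s_i$ of this group, open its $s'_j$ and all deleted $s'_j$, and send the affected points along their edges. ∎

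**Theorem 4.** *From a routed clustering of cost $\Phi$, one can compute in polynomial time a feasible clustering of cost at most $\Phi+O(\varepsilon)(\Phi+\Phi_0)$.*

*Proof.* If $\kappa^-=0$, fill every cluster up to size $\kappa$ with dummy points at its site. These have routes of cost zero and no reference site.

*Step 1: depots.* Scan the relays in order of increasing $\rho$. Make $z$ a *depot* if $B(z,4\rho(z))$ is disjoint from the corresponding discs of the earlier depots. Each relay $y$ can then be assigned to a depot $z$ with $\rho(z)\le\rho(y)$ and $|y-z|\le8\rho(y)$. If $t_z$ counts the relay visits assigned to $z$, then
$$\sum_z t_z\rho(z)^2\le\Phi/M. \tag{2}$$
Every relay $y\in B(z,3\rho(z))$ has $\rho(y)\ge\rho(z)/8$, because its depot either is $z$ or lies outside $B(z,4\rho(z))$.

Let $e(x)$ be the route cost of $x$ plus $|x-c(x)|^2$, with $e=0$ for dummies. Let $X_z$ be the set of points whose reference site is in $B(z,\rho(z))$. Let $Y_z$ be the set of points whose route ends in $B(z,2\rho(z))$. Put $E_z=e(X_z\cup Y_z)$, so that $\sum_zE_z\le2(\Phi+\Phi_0)$.

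Call $x\in X_z\cup Y_z$ *short* for $z$ if $e(x)<\rho(z)^2/100$. Its route cannot pay for a relay in $B(z,3\rho(z))$. Follow the route forwards if $x\in X_z$, and backwards if $x\in Y_z$. This shows that a short point uses no relay, lies in $B(z,3\rho(z))$, and belongs to $Y_z$.

We distinguish three types of depots.

1. There are at least $24\kappa$ short points. These are the *candidates* of $z$.
2. There are fewer short points, and $|X_z|\ge m\kappa$. The candidates are the $24\kappa$ points of $X_z$ with least $e$. Both $\rho(z)^2$ and their values of $e$ are $O(E_z/(m\kappa))$, and hence so are their squared distances to $z$.
3. Neither holds. This requires $\kappa^-=0$, since $|X_z|\ge M\kappa^-$.

A point is a candidate of at most one depot of each of the first two types. By Hall's theorem, these depots have pairwise disjoint sets $W_z$ of $12\kappa$ candidates each.

*Step 2: moving endpoints.* Regard the pairs $(z_{i-1},z_i)$ of all routes as arcs. Replace each $z_0$ by its point $x$, and each relay by its depot. Then treat the depots as follows.

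- If $z$ has type 1 and $t_z\le\kappa$, delete the arcs of $t_z$ points of $W_z$. Move the $t_z$ relay tails at $z$ to these points, and the $t_z$ relay heads to their sites. The depot disappears.
- If $z$ is any other depot of type 1 or 2, move the points of $W_z$ to $z$.
- If $z$ has type 3, open 12 extra sites at $z$ and fill them with dummies.

By (1), (2) and the bound for type 2, the total squared displacement of arc endpoints is $O((\Phi+\Phi_0)/m)$. Each remaining depot $z$ is entered by $t_z$ arcs, and at least $12\kappa+t_z$ arcs start at its location. We distinguish a depot from a site at the same location.

*Step 3: removing the depots.* We decrease $\sum t_z$ without increasing the total squared arc length or changing the number of arcs into any site. Call $z$ *active* if $t_z>0$. If every active depot sends an arc to an active depot, we delete a cycle of such arcs.

Otherwise, all arcs starting at some active $z$ end at sites. Move every site to the centroid of the tails of its arcs.

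Suppose that no site located at $z$ receives an arc from $z$. Divide the plane into six cones of angle $60^\circ$ with apex $z$. The sites in some cone receive at least $2\kappa$ arcs from $z$. Among these receiving sites, let $s$ be nearest to $z$, and let $a_1,\dots,a_u$ be the tails of its arcs. Since $u\le\kappa$, there are $u$ arcs $(z,s_i)$ to other sites of the cone. The choice of $s$ gives $|s-s_i|\le|z-s_i|$. As $s$ is a centroid, with indices modulo $u$,
$$\frac1u\sum_{j=1}^u\sum_{i=1}^u|a_{i+j}-s_i|^2=\sum_i|a_i-s|^2+\sum_i|s-s_i|^2 .$$
So for some $j$ we may replace these $2u$ arcs by the arcs $(a_{i+j},s_i)$, move $s$ to $z$, and give it $u$ arcs of length zero.

In either case, some arc now leads from $z$ to a site located at $z$. Delete it, and redirect one arc entering the depot $z$ to that site. This decreases $t_z$.

When all $t_z$ vanish, the arcs assign the points to the sites. Move the points back and discard the dummies. By Minkowski's inequality, the result has cost
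$$F_1\le\Phi+O(m^{-1/2})(\Phi+\Phi_0).$$
It has $k+12q$ sites, where $q$ is the number of depots of type 3.

*Step 4: closing sites.* Let $q\ge1$. We build a second clustering from the reference. For each $z$ of type 3, close the at least $M$ reference sites in $B(z,\rho(z))$ and open $m$ sites at $z$. These can hold all of $X_z$.

If $E_z\ge m\kappa\rho(z)^2$, send $X_z$ to $z$, at cost at most $4E_z$. Otherwise $|Y_z|\le24\kappa+100m\kappa$. As all routed clusters are full, at most $124m$ of their sites lie in $B(z,2\rho(z))$. Open these too. Send the short points of $X_z$ to their routed sites and the others to $z$, at cost at most $202E_z$.

This clustering has cost $O(\Phi+\Phi_0)$ and at most $k-qM/2$ sites. Since $M=m^3$, Lemma 3 with $p=m$ removes at least $12q$ sites from the first clustering, at an additional cost of $O((\Phi+\Phi_0)/m)$. ∎

## 4 Decompositions of Planar Meshes

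### 4.1 Regions and Chains

A *mesh* is a connected plane graph $G=(V,E)$, obtained by deleting one vertex from a simple triangulation $G^+$ of the sphere, with the following properties. It has at most $N$ vertices and maximum degree at most 12. Its vertices have integer *lengths* $1\le\ell_v\le N$, and $\ell_u\le4\ell_v$ for adjacent $u,v$.

The length of a path is the sum of the lengths of its vertices, including both ends. Let $d$ be the resulting distance, so that $d(v,v)=\ell_v$. Put $L=\lceil\log_2N\rceil$.

A *region* is a nonempty connected set $R\subset V$. Its *holes* are the components of $G^+-R$. Each face of $G[R]$ either is a triangle of $G^+$ or contains exactly one hole. Indeed, the triangles inside a face are connected across edges that have an end outside $R$.

A *split* partitions a region into two regions. The edges between them form a cycle in the dual of $G[R]$. Break this cyclic sequence at every face containing a hole, or at an arbitrary place if there is none. The pieces are the *chains* of the split. Consecutive edges of a chain lie on a common triangle.

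A chain is *scaled* if each edge has a designated end, its *anchor*, and the chain is divided into consecutive *links* with integer *scales* $1\le r_i\le N^2$ such that:

- $r_{i+1}=\Theta(r_i)$, and any two anchors in the union of links $i$ and $i+1$ have distance $O(r_i)$ (for the last link, within that link);
- each link is declared *fine* or *coarse*, and a fine link is a single edge whose scale is the length of its anchor.

For a collection of scaled chains, the *load* $\lambda(v)$ is $1/\ell_v$ times the sum of the scales of all edges that are anchored at $v$ and lie in coarse links.

A *hierarchy* splits $V$ recursively into single vertices. Every edge then lies in exactly one chain. An *interval* of a region $R$ of the hierarchy is a maximal run of consecutive edges of a chain that each have exactly one end in $R$.

**Theorem 5.** *Given a mesh, weights $w:V\to\mathbb Q_{>0}$ and an integer $\xi\ge L$, one can compute in polynomial time a hierarchy with scaled chains such that every region has $O(1)$ intervals, every chain has $O(\xi)$ links, and*
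$$\sum_vw(v)\lambda(v)=O(L/\xi)\,w(V).$$

We deduce this from the following lemma, whose proof takes the rest of the section.

**Lemma 6.** *Let $R$ be a region with at least two vertices and at most nine holes, and let $\omega$ be a probability distribution on $R$. In polynomial time, $R$ can be partitioned by $O(1)$ splits with scaled chains so that:*

1. *each chain has $O(\xi)$ links, and $\sum_v w(v)\lambda(v)=O(w(R)/\xi)$;*
2. *each final part $Q$ with $|Q|\ge2$ has $\omega(Q)\le2/3$, and $R\setminus Q$ lies in one hole of $Q$.*

*Proof of Theorem 5.* We apply Lemma 6 recursively and alternate between balancing criteria, a familiar device [18]. In turn, $\omega$ is proportional to the count of vertices, of intervals, and of holes. An interval is counted at the end in $R$ of its first edge, and a hole at one of its neighbors. The recursion has depth $O(L)$, which gives the bound on the load.

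All holes of a part $Q$ with $|Q|\ge2$, except one, are holes of $R$ whose neighbors all lie in $Q$. So the number $h$ of holes becomes at most $h+1$ in general, and at most $2h/3+1$ in every third round. Starting from $h=1$, it is at most nine whenever the lemma is applied. Intermediate regions have $O(1)$ holes.

A split of a region with $h$ holes creates at most $h$ chains. It breaks an old interval only between consecutive edges $uv,u'v$ such that $v$ is outside the region and $uu'$ is cut. The triangle $uu'v$ lies in a face containing a hole, and the dual cycle visits each face at most once. Hence there are at most $2h$ breaks. The number of intervals thus grows by $O(1)$ per round, and the inherited ones decrease by a factor $2/3$ in every third round. It stays bounded. ∎

### 4.2 Patches

Fix $R$ and $\omega$ as in Lemma 6. Until the end of Section 4, $d$ is the distance in $G[R]$, which is at least the distance in $G$.

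Place a vertex with $\omega=0$ in every face containing a hole and join it to all corners of that face. We call these vertices holes as well. The result $\hat G$ is a loopless triangulation, possibly with parallel edges.

Let $\partial C$ be the set of vertices of $\hat G$ outside $C$ with a neighbor in $C$. We will use the following fact.

**(T)** If $C$ and its complement are connected, then $\partial C$ is connected.

Indeed, the cut edges form a dual cycle, and consecutive ones share a triangle.

A set is *heavy* if its $\omega$-weight exceeds $2/3$. It is *central* if its removal from $\hat G$ leaves no heavy component. Two sets *touch* if they intersect or are adjacent.

**The resolution.** Put $\tau=w(R)/\xi^2$. For each $v$, take the smallest ball $\{u:d(v,u)\le t\}$ of $w$-weight at least $\tau$. Select disjoint balls greedily by increasing radius, and let $P$ be the set of their centers. Then $|P|\le\xi^2$. Put $r(v)=\min_{p\in P}d(v,p)$. This is less than twice the radius of the ball at $v$, and a ball consisting of a single vertex is always selected. Therefore
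$$w(\{u:d(v,u)\le r(v)/2\})<\tau\ \text{ for all }v,\qquad w(v)<\tau\ \text{ for }v\notin P. \tag{3}$$
Both properties persist when $P$ is enlarged.

Define $g(v)=1$ for $v\in P$, and $g(v)=r(v)w(v)/(\tau\ell_v)$ otherwise. We also use a version of the distance-ratio metric of Gehring and Osgood [14],
$$J(u,v)=\log\Bigl(1+\frac{d(u,v)}{\min\{r(u),r(v)\}}\Bigr).$$
It satisfies the triangle inequality because $r(v)\le r(u)+d(u,v)$. Adjacent vertices have $J\le\log6$.

A *patch* is a connected set $Z\subset R$ whose $J$-diameter and total $g$-value are at most a sufficiently large absolute constant $C_0$. Connected subsets of patches are patches.

**Local sets.** If $\ell_v\ge r(v)/40$, put $K_v^\circ=Z_v=\{v\}$. This is a patch by (3).

Otherwise, for $t\in(r(v)/40,r(v)/20)$, let $K_v^\circ=\{u:d(v,u)<t\}$. Let $S_v$ be its set of neighbors in $R\setminus K_v^\circ$, and put $K_v=K_v^\circ\cup S_v$. All of $K_v$ lies within distance $5t\le r(v)/4$ of $v$. A vertex $u$ belongs to $S_v$ for a set of $t$ of measure at most $\ell_u$. By (3), we can therefore choose $t$ so that
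$$\sum_{u\in S_v}w(u)/\ell_u\le40\tau/r(v),\qquad\text{and hence } g(S_v)\le50. \tag{4}$$

While $G[R]-K_v$ has no heavy component for some such $v$, add $v$ to $P$ and recompute. Consider two successive sets $K_v,K_{v'}$ found in this process, with resolutions $r,r'$.

If they are disjoint, let $Q$ be the component of $G[R]-K_v$ containing $K_{v'}$. Then $Q$ is not heavy. Neither is $R\setminus Q$, since it is connected and avoids $K_{v'}$. Split $R$ into these two parts, anchor the cut edges in $S_v$, and make each chain one coarse link of scale $r(v)$. By (4), this proves Lemma 6.

If they intersect, then $r'(v')\le d(v,v')\le r(v)/4+r'(v')/4$, so $r'(v')\le r(v)/3$. This can happen only $O(L)$ times in succession. We may thus assume that $|P|=O(\xi^2)$ and that every $G[R]-K_v$ has a heavy component $C$.

Let $A$ be the component of $\hat G-\partial C$ containing $K_v^\circ$, and put $Z_v=\partial A$. The complement of $A$ is connected, so $Z_v$ is connected by (T). It separates $K_v^\circ$ from $C$ and consists of holes and vertices of $S_v$.

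Every vertex of $Z_v$ is adjacent to both $A$ and $C$. A hole in $Z_v$ is therefore adjacent to at most two components of $Z_v\cap R$, as three would give a $K_{3,3}$ minor. So $Z_v$ is a union of $O(1)$ patches and holes.

**Level sets.** For each integer $i$ and a threshold $t_i\in(2^i,2^{i+1})$, put
$$U_i=\{u:r(u)<t_i\},\qquad \Lambda_i=\{u\notin P:r(u)-\ell_u<t_i\le r(u)\}.$$
For $u\notin P$, the next vertex $u'$ on a shortest path to $P$ satisfies
$$r(u')=r(u)-\ell_u\ge r(u)/5. \tag{5}$$
Hence each $u\in\Lambda_i$ has a neighbor in $U_i$ and satisfies $2^i\le r(u)\le10\cdot2^i$. For uniformly random thresholds, $u$ lies in at most $10\ell_u/r(u)$ of the sets $\Lambda_i$ in expectation. Choosing each $t_i$ to minimize $g(\Lambda_i)$ thus gives
$$\sum_ig(\Lambda_i)\le10\xi^2. \tag{6}$$

Choose nested sets $P_{i+1}\subset P_i\subset P$ such that $P_i$ is maximal with pairwise distances at least $2^i$. A path of length less than $2^i$ between points of $P$ lies in $U_i$. So every vertex of $U_i$ is within distance $3\cdot2^i$ of $P_i$ inside $G[U_i]$. A shortest-path forest divides $U_i$ into connected *cells* of this radius, with roots in $P_i$.

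Call a connected subset of $\Lambda_i$ *large* if it has $g$-value at least 1 or is adjacent to three cells. A connected subset that is not large has diameter $O(2^i)$, and so is a patch.

Partition $\Lambda_i$ as follows. Grow a connected set among the remaining vertices, one vertex at a time, until it becomes large or exhausts its component. Remove it and repeat. If the set is large, *mark* its last vertex and call the rest, if nonempty, a *level patch*. Otherwise the whole set is a level patch.

Let $Y$ consist of $P$, the holes, and all marked vertices.

**Lemma 7.** $|Y|=O(\xi^2)$.

*Proof.* By (6), it suffices to count the sets adjacent to three cells. Suppose that $a_i$ such sets at level $i$ are adjacent to $b_i$ cells in total. Contracting sets and cells gives a planar bipartite graph, so $3a_i\le2(a_i+b_i)$, that is, $a_i\le2b_i$.

Each of these cells is joined to a different cell through at most two vertices of $\Lambda_i$. Its root therefore has a partner in $P_i$ within distance $26\cdot2^i$. We finish with the usual count for nested nets (cf. [16]). Roots in $P_{i+6}$ have distinct partners, all outside $P_{i+6}$. Hence $b_i\le2|P_i\setminus P_{i+6}|$ and $\sum_i b_i\le12|P|$. ∎

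### 4.3 A Connected Separator

The *cores* are the single holes, the sets $Z_v$, and the level patches.

**Lemma 8.** *One can find a sequence of $O(\xi)$ cores whose union is central, such that consecutive cores touch and only $O(1)$ of them contain a hole.*

*Proof.* We may assume that no single core is central. For a core $Z$, let its *filling* $\bar Z$ be the complement of the heavy component of $\hat G-Z$. It is connected, and $K_v^\circ\subset\bar Z_v$. The fillings cover $\hat G$. Fix one core for each inclusion-maximal filling.

*Step 1: maximal fillings that touch have cores that touch.* Let $\bar Z\ne\bar Z'$ be maximal, with heavy complements $C,C'$. Suppose that $Z$ and $Z'$ do not touch. If $Z'$ avoided $C$, then $C\subset C'$, contrary to maximality. So $Z'\subset C$, and likewise $Z\subset C'$. The connected set $\bar Z$ avoids $Z'$ and contains $Z$, so it lies in $C'$. Thus the two fillings are disjoint, and an edge between them would join $Z$ to $Z'$.

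Let $\Delta(u,v)$ be the least length of a sequence of maximal fillings in which consecutive ones touch, the first contains $u$, and the last contains $v$.

*Step 2: every vertex has $\Delta$-distance $O(1)$ from $Y$.* Let $\bar Z$ be a maximal filling containing the vertex. We may assume $Z\subset R\setminus P$. Let $z$ minimize $r$ on $Z$, and choose $i$ with $2^{i+1}\le r(z)/5<2^{i+2}$.

Call $u\in R$ *high* if $r(u)-\ell_u\ge t_i$, and *low* if $u\in U_i$. No edge joins a high vertex to a low one. Every other vertex is a hole or lies in $\Lambda_i\cup P$. By (5), all of $Z$ is high.

Follow a shortest path from $z$ to a nearest $p\in P$, and let $u$ be its first vertex that is not high. Then $u\in\Lambda_i\cup P$, and $r\ge r(z)/20$ on the path up to $u$. Step repeatedly from the current vertex $v$ to the first later vertex outside $K_v^\circ$. Each step spans a subpath of length at least $r(v)/40$, so we reach or pass $u$ in $O(1)$ steps. Hence $\Delta(z,u)=O(1)$.

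By the construction of the partition of $\Lambda_i$, we have $\Delta(u,Y)\le3$ unless $u$ lies in a level patch $Z'\subset\Lambda_i$ all of whose outside neighbors are high or low. Consider that case. For each component of $\hat G-Z'$, its vertices adjacent to $Z'$ form a connected set by (T). They are therefore all high or all low. On our path, the vertices before $u$ are high and those after $u$ are low. Consequently $Z$ and $p$ lie in different components of $\hat G-Z'$.

If the component containing $Z$ were not heavy, we would have $\bar Z\subset\bar Z'$, and so equality. Their common complement would then have all its neighbors in $Z\cap Z'=\emptyset$, which is impossible. Hence $p\in\bar Z'$ and $\Delta(u,p)=1$.

*Step 3: a partition into sets of diameter $O(\xi)$.* We combine the choice of sparse levels of Lipton and Tarjan [20] with a layering partition [6]. Fix a vertex $o$, and call $\Delta(o,v)$ the *depth* of $v$. Depths of adjacent vertices differ by at most one, and the vertices of depth at most $j$ form a connected set.

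By Lemma 7 and Step 2, there is a residue class modulo $\xi$ such that, for each depth in this class, all vertices of that depth are within $\Delta$-distance $O(1)$ of $O(\xi)$ points of $Y$. Select these depths and the depth 1.

For each selected $j$ and each component $H$ of the vertices of depth at least $j$, form a *block* from the vertices of $H$ whose depth is less than the next selected depth. The blocks partition the vertices, and every triangle meets at most two blocks.

For $j>1$, the complement of $H$ is connected. By (T), the vertices of $H$ adjacent to it form a connected set. They all have depth $j$, so this set has $\Delta$-diameter $O(\xi)$. Each vertex of the block reaches this set within $\xi$ fillings by following a shortest sequence towards $o$. Thus every block has $\Delta$-diameter $O(\xi)$; for $j=1$ this is immediate.

*Step 4: finding a central union.* The argument is a discrete form of the coning used for filling radii [15]. Choose a representative in each block. Join each vertex to its representative by a shortest sequence of maximal fillings, and do the same for the representatives of each pair of adjacent blocks. In the union of each sequence, fix a path between its two end vertices.

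For an edge $e=uv$, let $H_e$ be the union of the sequences of $u$, of $v$, and of their pair of blocks if these differ. The corresponding paths and $e$ add up modulo 2 to a cycle $z_e$ supported in $H_e$.

Suppose that no $H_e$ is central, and let $C_e$ be the heavy component of $\hat G-H_e$. The cycle $z_e$ bounds two complementary sets of faces. One of them contains all faces incident with $C_e$. Let $F_e$ be the other.

For a face $f$ with edges $e,e',e''$, the sum $f+F_e+F_{e'}+F_{e''}$ has zero boundary. So it is empty or consists of all faces. The three heavy sets $C_e,C_{e'},C_{e''}$ share a vertex, and no face at this vertex occurs in the sum. Hence the sum is empty. Adding over all $f$ counts each $F_e$ twice and shows that the set of all faces is empty, a contradiction.

So some $H_e$ is central, and we find it by trying all edges. Replace its fillings by their cores. Consecutive cores touch by Step 1. Their union is central, since a heavy connected set that avoids a core also avoids its filling. Finally, a given hole lies in at most two members of a shortest sequence. ∎

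### 4.4 Proof of Lemma 6

Break the cores of Lemma 8 into patches and holes. List these so that each after the first touches an earlier one, and all but $O(1)$ patches touch an earlier patch. Add their vertices one at a time. Grow each patch connectedly, starting next to an earlier patch if possible and next to an earlier hole otherwise.

Every prefix $A$ of this vertex sequence is connected in $\hat G$. Moreover, $A\cap R$ is a union of $O(\xi)$ patches and has $O(1)$ components.

Take the longest prefix $A$ for which $G[R]-A$ has a heavy component $C$. The next vertex $v$ lies in $C$, and $C-v$ has no heavy component. Each component of $R\setminus C$ contains a component of $A\cap R$, so there are $O(1)$ of them. Split them off one by one. Then split off the at most 12 components of $C-v$, leaving $\{v\}$.

If $Q$ is a component of $R\setminus C$, then $R\setminus Q$ is connected. If $Q$ is a component of $C-v$, then all other parts touch the connected set $A\cup\{v\}$, which avoids $Q$. This proves property 2.

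The cut edges at $v$ become fine links anchored at $v$. Now consider a chain between $C$ and a component $Q$ of $R\setminus C$. Anchor its edges in $Q$. The anchors lie in $A$, and consecutive anchors are equal or adjacent.

Divide the chain greedily into runs. Start a new run when an anchor has $J$-distance more than $3C_0$ from the first anchor of the current run. Let $a_1,\dots,a_p$ be patches of $A$ containing the first anchors of the runs. They lie in $Q$ and have two properties.

- No patch intersects two consecutive terms, by the triangle inequality for $J$.
- If $a,b,a,b$ is a subsequence, then $a$ and $b$ intersect. Indeed, both are connected and lie on the same side of the dual cycle.

We claim that $p$ is at most three times the number of distinct terms. This is clear if there is no repetition. Otherwise take a closest pair $a_i=a_{i'}$, with $b\ge1$ terms between them. These terms are distinct. The first is disjoint from $a_i$, and so is at least one of any two consecutive ones. Hence at least $\lceil b/2\rceil$ of them occur nowhere else in the sequence. Deleting $a_{i+1},\dots,a_{i'}$ removes $b+1\le3\lceil b/2\rceil$ terms and preserves both properties. The claim follows by induction.

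There are thus $O(\xi)$ runs. Since $g(A\cap R)=O(\xi)$, only $O(\xi)$ edges are anchored in $P$. Make each of them a fine link, and let the remaining pieces of the runs be coarse links. The scale of a link is the value of $r$ at its first anchor, which for an anchor in $P$ is its length.

Anchors in the same or consecutive links have $J$-distance $O(1)$, so the chain is scaled. Finally,
$$\sum_uw(u)\lambda(u)=O(\tau)\,g(A\cap R)=O(w(R)/\xi).$$
This proves Lemma 6, and with it Theorem 5. ∎

## 5 Combining Local Solutions

Suppose that each vertex $v$ of a mesh has a list of *options*. An option consists of a nonnegative cost, a count in $\{0,\dots,k\}$, and for each incident edge $e$ a vector $y_{v,e}\in\mathbb Z^T$ with $\|y_{v,e}\|_1\le N$. A *selection* picks one option per vertex, with total count $k$. Its cost is the sum of the option costs, and its *traffic* is $\sum_v\ell_v\sum_{e\ni v}\|y_{v,e}\|_1$.

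A selection is *consistent* if $y_{u,e}+y_{v,e}=0$ for all edges $e=uv$. In general, read each coordinate of $y_{u,e}+y_{v,e}$ as that many positive or negative units placed on $e$. The *defect* is the least cost of pairing all positive units with all negative units, and is infinite if this is impossible. A pair on edges $e,e'$ costs the least distance between an end of $e$ and an end of $e'$. This is positive even when $e=e'$.

**Theorem 9.** *Let $\eta\in(0,1/2)$, and suppose that a consistent selection exists. In time $N^{\mathrm{poly}(T/\eta)}$ times a polynomial in $k$ and the size of the lists, one can compute a selection $y$ such that, for every consistent selection $y^*$,*
$$\operatorname{cost}(y)+\operatorname{defect}(y)\le\operatorname{cost}(y^*)+O(\eta)\operatorname{traffic}(y^*).$$

*Proof. Step 1: a list of hierarchies.* We use multiplicative weights [1]; compare the minimax step in [19]. Choose $\xi=O(L/\eta)$ so that Theorem 5 gives $\sum_v w(v)\lambda(v)\le\eta w(V)$. All loads are at most $B=12N^2$.

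Start with $w=1$. In each of $I=\lceil BL/\eta\rceil$ rounds, compute a hierarchy and multiply $w(v)$ by $1+\lambda(v)/B$. Summing the loads over the rounds, we have at the end
$$2^{\sum\lambda(v)/B}\le w(v)\le Ne^{\eta I/B}.$$
So the average load of every vertex is at most $3\eta$. For a given $y^*$, one of the hierarchies therefore satisfies
$$\sum_{e=uv\text{ coarse}}r_e\bigl(\|y^*_{u,e}\|_1+\|y^*_{v,e}\|_1\bigr)\le6\eta\operatorname{traffic}(y^*), \tag{7}$$
where $r_e$ is the scale of the link containing $e$. We process every hierarchy and keep the best result.

*Step 2: signatures.* Replace each fine link by $T$ links of the same scale, one for each coordinate. A chain now has $q=O(T\xi)$ links. For a selection, let $p_i$ be the sum of all entries of the vectors $y_{v,e}$ in the first $i$ links, with $v$ on one fixed side of the split. Let $p'_i$ be minus the corresponding sum on the other side.

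A *signature* consists of integers $S\ge0$, $z$ and $n_1,\dots,n_{q-1}$. Put $u_i=\eta S/(qr_i)$. The sequence $p$ *fits* the signature if
$$p_q=z,\qquad n_iu_i\le p_i\le(n_i+1)u_i\quad(i<q).$$
The *canonical* signature of $p$ has $S=\sum_ir_i|p_i-p_{i-1}|$, $z=p_q$ and $n_i=\lfloor p_i/u_i\rfloor$, with $n_i=0$ if $S=0$.

As in Cohen-Addad's scheme for planar $k$-median [7], the aim is to spend only $O(\log N)$ bits on a boundary. There are $N^{O(1)}$ choices of $S$ and $z$. For $S>0$, the integers $\lfloor|p_i-p_{i-1}|/u_i\rfloor$ add up to at most $q/\eta$. Together with the signs of the increments, they can be chosen in $(1/\eta)^{O(q)}$ ways. Given these data and $n_{i-1}$, the value $p_i$ is confined to an interval of length $u_{i-1}+u_i=O(u_i)$. This leaves $O(1)$ choices for $n_i$, and is where comparability of consecutive scales is needed.

We can thus enumerate a family of $N^{\mathrm{poly}(T/\eta)}$ signatures that contains all canonical ones.

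*Step 3: bounding the defect.* Suppose that $p$ and $p'$ fit the same signature. First pair as many units as possible within each link. No such pairs occur in a fine link, which now has a single coordinate. In a coarse link, each pair costs $O(r_i)$.

Since $p_q=p'_q$, the remaining units can be paired in order along the chain. Exactly $|p_i-p'_i|\le u_i$ pairs pass between links $i$ and $i+1$, at cost $O(r_i)$ each. So if both sides of every chain fit a common signature, the defect is at most
$$C\Bigl(\eta\sum_{\text{chains}}S+\sum_{e=uv\text{ coarse}}r_e\bigl(\|y_{u,e}\|_1+\|y_{v,e}\|_1\bigr)\Bigr) \tag{8}$$
for an absolute constant $C$.

For $y^*$ we have $p=p'$, and we use the canonical signatures. The fine links contribute at most $\operatorname{traffic}(y^*)$ to $\sum S$. By (7), the value of (8) is then $O(\eta)\operatorname{traffic}(y^*)$.

*Step 4: dynamic programming.* We minimize the cost plus (8) over all selections and all choices of enumerated signatures that both sides fit.

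A state of a region records its total count. For each interval, it also records the signature of the chain and the exact partial sums, on the region's side, just before and just after the interval. As there are $O(1)$ intervals, there are $(k+1)N^{\mathrm{poly}(T/\eta)}$ states.

At a single vertex we try all options. We check the count, the partial sums, the fitting conditions at the link ends within each interval, and that the sum at the start of a chain is zero. We charge the option's cost and its terms in the second sum of (8).

At a split we combine states of the two parts and add their counts. Intervals that join to form a longer interval must agree on the signature and on the partial sum at their junction. Each chain of the split is a whole interval of both parts. Both must record the same signature for it, and we charge $C\eta S$. By induction, the entry for $V$ with count $k$ is the required minimum. ∎

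## 6 The Approximation Scheme

We now prove Proposition 2. Put $\Psi=\mathrm{OPT}+\Phi_0$ and $\theta=1/(100M)$. We will choose small powers of two $\gamma$, $\delta$ and $\eta$, in this order, each with reciprocal $O_\varepsilon(1)$.

### 6.1 Tiles and Local Problems

Starting from $[0,N_0]^2$, divide a square into four as long as its side exceeds $1/100$ of the value of $\rho$ at its center. Call the final closed squares *tiles*. On a tile $v$ of side $\sigma_v$ we have
$$99\sigma_v\le\rho\le202\sigma_v .$$
Hence $\sigma_v\ge2^{-7}$, and the sides of touching tiles differ by a factor of at most two.

Join tiles that share a boundary segment, and add one diagonal wherever four tiles meet. With $\ell_v=(2^7\sigma_v)^2$, this is a mesh for a sufficiently large $N=n^{O_\varepsilon(1)}$.

**Homes.** Join two locations $c,c'$ of reference sites if $|c-c'|\le5\theta\min\{\rho(c),\rho(c')\}$. The open disc of radius $\rho(c)$ about $c$ contains fewer than $M$ locations. Steps within $B(c,\rho(c)/2)$ have length at most $7.5\,\theta\rho(c)$. So the component of $c$ lies in $B(c,\rho(c)/10)$. Choose a representative in each component, and write $\hat c$ for that of $c$.

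Call $x\in X$ *attached* if $|x-c(x)|\le\theta\rho(x)$. Let $\hat x$ be the representative of $c(x)$ in that case, and $\hat x=x$ otherwise. Then $|x-\hat x|\le\rho(x)/8$. The *home* of $x$ is the tile containing $\hat x$, with a fixed rule for ties.

The locations $c$ with $\hat c$ in tile $v$ satisfy $90\sigma_v\le\rho(c)\le225\sigma_v$. They are therefore within distance $47\sigma_v$ of each other, and there are fewer than $M$ of them. If one of them has $\rho(c)>1$, this bound also holds with multiplicities.

**Labels and sites.** Let $\Gamma_v$ consist of the points of $\delta\sigma_v\mathbb Z^2\cap[0,N_0]^2$ within distance $\sigma_v/\delta$ of tile $v$. We call them *labels*. Their number is at most some $T=O(\delta^{-4})$.

For each location $c$ with $\hat c$ in $v$ and each integer $0\le i\le\log_2(2N_0)$, take the points of $c+\gamma2^i\mathbb Z^2$ within distance $2^{i+1}$ of $c$. Let $\Sigma_v$ be the set of all these points. Then $|\Sigma_v|=O_\varepsilon(\log n)$.

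A multiset of at most $k$ sites is *allowed* at $v$ if it consists of any number of sites in $\Gamma_v$ and at most $|\Sigma_v|+2M\beta$ sites in $\Sigma_v$. There are at most $(k+1)^T2^{2|\Sigma_v|+2M\beta}=n^{O_\varepsilon(1)}$ allowed multisets.

**Options.** For $e=uv$, index the coordinates of $y_{v,e}$ by $\Gamma_u\cap\Gamma_v$, padding with zeros. Given such vectors and an allowed multiset, consider the following flow problem.

Each point with home $v$ supplies one unit. Each label $a\in\Gamma_v$ has net supply $\sum_{e\ni v}y_{v,e}(a)$. Each site must receive between $\kappa^-$ and $\kappa^+$ units. The arcs are uncapacitated and have the following costs.

| Arc | Cost |
|---|---|
| point $x$ to site $s$ | $\lvert x-s\rvert^2$ |
| point $x$ to label $a$ | $M\lvert x-a\rvert^2$ |
| label $a$ to label $b$ | $\lvert a-b\rvert^2+M\rho(b)^2$ |
| label $a$ to site $s$ | $\lvert a-s\rvert^2$ |

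Each feasible problem gives an option. Its cost is the minimum cost of an integral flow, and its count is the number of sites. All options can be listed in time $n^{O_\varepsilon(1)}$.

### 6.2 Correspondence of Selections and Clusterings

**Lemma 10.** *There is $K=O_\varepsilon(1)$ such that every selection $y$ of finite defect yields, in polynomial time, a routed clustering of cost at most $\operatorname{cost}(y)+K\operatorname{defect}(y)$.*

*Proof.* Superimpose the local flows, identifying labels at the same position. Flow is conserved at the labels, except that it vanishes at each negative unit and appears at each positive unit.

For each pair in an optimal pairing, take a shortest path of tiles between the two edges. Send one unit from the negative label to the positive label, with relays at the centers of these tiles and at the final label. Each tile $v$ on the path contributes cost $O_\varepsilon(\ell_v)$. Now decompose the flow into paths and discard the cycles. The paths are routes with cost (1), and there are $k$ sites with feasible loads. ∎

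**Lemma 11.** *For suitable $\gamma$ and $\delta$, there is a consistent selection of cost at most $\mathrm{OPT}+\varepsilon\Psi$ and traffic $O_\varepsilon(\Psi)$.*

*Proof.* Take an optimal clustering, and let $s(x)$ be the centroid of the cluster of $x$. Sites of empty clusters can be placed at any label.

*Step 1: points that stay at home.* Call $x$ *settled* if it is attached, $|x-s(x)|\le\theta\rho(x)$, and $\rho(x)>2$. If $x,x'$ are settled points of one cluster, then
$$|c(x)-c(x')|\le2\theta(\rho(x)+\rho(x'))\le5\theta\min\{\rho(c(x)),\rho(c(x'))\},$$
so $\hat x=\hat x'$.

Call a nonempty cluster *tight* if at least half of its points are settled, and *loose* otherwise. For the site $s$ of a tight cluster, let $\hat s$ be the common value $\hat x$ of its settled points. For a loose cluster put $\hat s=s$. In both cases $|s-\hat s|\le\rho(s)/4$. The home of the cluster is the tile containing $\hat s$.

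Settled points of tight clusters will use direct arcs in their home tile. Call all other points *mobile*. An unsettled point satisfies
$$\rho(x)^2\le\theta^{-2}\bigl(|x-c(x)|^2+|x-s(x)|^2\bigr)+4 .$$
The settled points $x$ of a loose cluster can be matched to distinct unsettled points $x'$ of that cluster. Then $\rho(x)\le2\rho(s(x))\le2\rho(x')+2|x'-s(x')|$. Since $n\le\mathrm{OPT}$, we obtain
$$\sum_{x\text{ mobile}}\rho(x)^2=O(\theta^{-2})\Psi. \tag{9}$$

*Step 2: routes with short hops.* For a mobile point $x$, choose a cheapest route with $z_0=x$ and all relays on the segment $[x,s(x)]$. One exists because every relay costs at least $M$. Its cost is at most $|x-s(x)|^2$. Together with (9), this gives
$$\mathcal E:=\sum_{x\text{ mobile}}\ \sum_{i=0}^t\rho(z_i)^2=O(\theta^{-2})\Psi .$$

We claim that every point $z$ on a hop $[a,b]=[z_{i-1},z_i]$ satisfies
$$|a-b|\le4M\rho(z). \tag{10}$$
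We may assume $|a-b|>4\rho(z)$. Move from $z$ a distance $\rho(z)$ towards the farther end, reaching $z'$. Both $|z'-a|$ and $|z'-b|$ are at least $\rho(z)$, and one is at least $|a-b|/2$. Inserting a relay at $z'$ does not lower the cost, so
$$\rho(z)|a-b|\le2|z'-a||z'-b|\le M\rho(z')^2\le4M\rho(z)^2 .$$
This proves (10). In particular, $\rho$ varies by a factor of at most $1+4M$ along a hop.

*Step 3: rounding.* Round each starting point and relay of a mobile route, and each loose site, to the grid $\gamma\sigma_v\mathbb Z^2$ of the tile $v$ containing it. Write $\tilde z$ for the image of $z$, so that $|z-\tilde z|\le\gamma\rho(z)$.

For a tight site $s$ with home $v$, choose a settled point $x$ of its cluster that minimizes $|s-c(x)|$. Move $s$ to a point of $\Sigma_v$ at distance at most $2\gamma(1+|s-c(x)|)$. Summed over all points of tight clusters, the squares of these displacements are $O(\gamma^2)\Psi$.

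The routed cost is the squared norm of a vector with entries $\sqrt M|x-z_0|$, $|z_i-z_{i-1}|$ and $\sqrt M\rho(z_i)$. Rounding changes this vector by $O(\gamma\sqrt{M(\mathcal E+\Psi)})$ in norm. Choose $\gamma$ so that the cost becomes at most $\mathrm{OPT}+\varepsilon\Psi$.

Settled points have $\rho(c(x))>1$, so fewer than $M\kappa$ of them have home $v$. The tight clusters with home $v$ therefore contain fewer than $2M\kappa$ points. If $\kappa^->0$, there are at most $2M\beta$ such clusters. If $\kappa^-=0$, repack those with the same rounded site so that at most one is nonempty and not full. At most $|\Sigma_v|+2M$ nonempty ones remain. In both cases the multiset of sites at $v$ is allowed.

*Step 4: the selection.* Consider a hop $[z_{i-1},z_i]$ of a mobile point. Extend it by $[\hat x,x]$ if it is the first hop, and by $[s,\hat s]$ if it is the last. By (10), the resulting polygonal path meets $O_\varepsilon(1)$ tiles. They form a connected set in the mesh, and their sides are within a factor $O_\varepsilon(1)$ of $\rho(z_{i-1})$. These bounds do not depend on $\delta$. For small enough $\delta$, the point $\tilde z_{i-1}$ is a label of all these tiles.

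Carry one unit with label $\tilde z_{i-1}$ along a simple path of these tiles, from the tile of the first point of the polygonal path to the tile of its last point. The arc from $x$ to $\tilde z_0$ is used in the home of $x$. The arc into a relay $\tilde z_i$ is used in the tile of $z_i$. The final arc is used in the home of the cluster.

Let $y^*_{v,e}(a)$ be the net number of units with label $a$ that enter $v$ through $e$. These vectors are polynomially bounded and consistent. The arcs just described solve the local flow problems at total cost at most $\mathrm{OPT}+\varepsilon\Psi$. Each hop contributes $O_\varepsilon(\rho(z_{i-1})^2)$ to the traffic, for a total of $O_\varepsilon(\mathcal E)=O_\varepsilon(\Psi)$. ∎

*Proof of Proposition 2.* Divide all option costs by $K$ and apply Theorem 9. For small enough $\eta$, Lemmas 10 and 11 give a routed clustering of cost at most $\mathrm{OPT}+2\varepsilon\Psi$. Theorem 4 turns it into a feasible clustering of cost at most $\mathrm{OPT}+O(\varepsilon)\Psi$. Since $T$ and $1/\eta$ are $O_\varepsilon(1)$, the running time is $n^{O_\varepsilon(1)}$. ∎

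## 7 Application to the Electoral District Design Problem

In the model of [4], municipalities are points weighted by their numbers of voters, and they may be assigned fractionally. Let $\Omega$ be the total number of voters. Fix a rational tolerance $\alpha\in[0,1)$, and require each district to have weight between $(1-\alpha)\Omega/k$ and $(1+\alpha)\Omega/k$.

A *power diagram* has the cells $\{x:|x-s_i|^2+\mu_i\le|x-s_l|^2+\mu_l\text{ for all }l\}$, for real parameters $\mu_i$. It is *feasible* for a plan if each cell contains all municipalities that contribute to the corresponding district.

**Corollary 12.** *For fixed $\alpha$ and $\varepsilon>0$, one can compute, in time polynomial in $\Omega$, $k$ and the input length, a fractional plan with a feasible power diagram such that the population bounds hold, at most $k-1$ municipalities are split, and the moment of inertia is at most $1+\varepsilon$ times the minimum over all fractional plans satisfying these bounds.*

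*Proof.* Multiply the weights by $k$ and by the denominator of $\alpha$, and replace each municipality by that many points. For fixed sites, the best assignment is a flow problem with integral data. Hence the fractional optimum equals $\mathrm{OPT}$, up to this scaling.

Apply Theorem 1, and keep the resulting sites and cluster weights. By [4, Corollary 2 and the proof of Lemma 4], an optimal vertex of the assignment program for these data splits at most $k-1$ municipalities, and an optimal dual solution defines a feasible power diagram. ∎

Two simple reductions show that Theorem 1 cannot be strengthened in the most obvious ways.

**Proposition 13.** *Unless $\mathrm P=\mathrm{NP}$, planar balanced $k$-means has no fully polynomial approximation scheme. If the $k$ sizes are prescribed individually, then, even when they differ by a factor of at most two, no polynomial-time algorithm achieves a finite ratio unless $\mathrm P=\mathrm{NP}$.*

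*Proof.* The moment of inertia of three distinct lattice points is a multiple of $1/3$. It is at least $4/3$, with equality exactly for a right tromino. So $3k$ distinct lattice points have $\mathrm{OPT}=4k/3$ if and only if the corresponding squares can be tiled by right trominoes. Deciding this is NP-complete [21].

For the second statement, take an instance of the strongly NP-complete problem 3-Partition [11], with $3q$ numbers in $(B/4,B/2)$ that add up to $qB$. Use these numbers as cluster sizes, and place $B$ points at each of $q$ locations. The optimum is zero if and only if the instance is solvable. ∎

## 8 Conclusion

The moment of inertia of a balanced or capacitated planar clustering can be minimized to any fixed relative accuracy in polynomial time, for any number of clusters. Theorem 9 makes no assumption on the local costs, so it may also be useful for other nonconvex flow problems on planar graphs.

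The exponent of the running time is far too large for practical use. Populations enter the running time by their value rather than their encoding length, and sites are chosen freely rather than from a given set. Our proof also does not cover positive lower bounds with an unbounded ratio $\kappa^+/\kappa^-$. We do not know whether a running time of the form $f(\varepsilon)\,n^{O(1)}$ is possible.
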